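\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pp}{{\mathbb P}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\mfm}{\mathfrak m}

\begin{document}

\title{Murphy's law to first order for the Hilbert scheme of smooth space curves}
\author{Claude}
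\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study which equations define the Hilbert scheme $\HH(d,g)$ at a smooth connected curve in $\pp^3$. Let $X$ be any singularity over $\overline{\mathbb Q}$, or over an algebraically closed field of odd characteristic, with minimal equations $f_1(x),\dots,f_r(x)$. We prove that there is a smooth connected space curve at which $\HH(d,g)$ is defined, up to a smooth factor, by exactly $r$ equations $f_i(x)+q_i(x,z)$ with $q_i\in(z)^2$. Thus $\HH(d,g)$ agrees with the product of $X$ and a smooth germ to first order along all of $X$, nilpotent structure included. The corresponding family of curves over $X$ extends over a square-zero thickening of $X$ only if the thickening is split. The family is constructed from a class in the algebraic $K$-group $K_3$.

We also show that the graded Betti numbers and the cohomology of the general curve do not determine the dimension of a generically smooth component of $\HH(d,g)$. Hence the biliaison invariant in Kleppe's dimension formula cannot be expressed through these numbers.
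\end{abstract}

{\small\tableofcontents}

\section{Introduction.}

The purpose of this paper is to find out how general the local equations of the Hilbert scheme $\HH(d,g)$ of space curves can be. In \cite{K} Kleppe uses biliaison to study the dimension and the smoothness of Hilbert schemes in codimension 2. His smoothness criteria need small Rao modules, and he gives obstructed examples just outside their range. For arbitrary Rao modules one would like to know whether the equations are subject to any restriction at all.

Recall that Mumford found a non-reduced component of $\HH(14,24)$ whose general curve is smooth (\cite{Mu}). Vakil proved that every singularity of finite type over $\mathbb Z$ occurs, up to a smooth factor, on the Hilbert scheme of surfaces in $\pp^4$, and on that of smooth curves in projective spaces of unrestricted dimension (\cite{V}). He calls this Murphy's law. Jelisiejew proved it up to retraction for points in $\mathbb A^{16}$ (\cite{J}). These constructions do not apply in dimension three. There, the earlier result closest to ours is De Clercq's example of three commuting matrices in positive characteristic without commuting lifts modulo $p^2$ (\cite{DC}).

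For smooth space curves, Murphy's law would say that every ring $k[[x]]/(f_1,\dots,f_r)$ of finite type occurs in the form
$$\widehat{\sO}_{\HH(d,g),(C)}[[t]]\ \cong\ k[[x,z]]/(f_1,\dots,f_r),$$
where $x$, $z$ and $t$ are finite sets of variables. We prove that this holds up to terms of order at least two in $z$, i.e.
\begin{equation}\label{intro}
\widehat{\sO}_{\HH(d,g),(C)}[[t]]\ \cong\ k[[x,z]]/(f_1+q_1,\dots,f_r+q_r),\qquad q_i\in(z)^2
\end{equation}
(Theorem~\ref{main}). Nothing is truncated in the variables $x$, and the $f_i$ need not form a regular sequence or generate a radical ideal. We do not prove Murphy's law itself: we have no control over the $q_i$, and we do not know whether they can be made to vanish in characteristic zero.

There are two things to achieve in \eqref{intro}. The first is the absence of terms linear in $z$. For this we need a family over $A=k[x]_{(x)}/(f)$ which is obstructed along \emph{every} non-split square-zero extension of $A$, including those which only vary a modulus of the singularity. In section 3 we find one class in Andr\'e--Quillen homology which detects all these extensions. Using theorems of Dundas, Lindenstrauss and McCarthy we lift it to $K_3$, and three \v Cech boundary maps, one for each dimension of $\pp^3$, bring it down to $K_0$. The use of infinitesimal $K$-theory to study deformations of cycles goes back to Bloch (\cite{Bl}).

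The second is the absence of further equations. In section 4 we remove all other obstructions by attaching a general two-term linear complex. Here we use the stability of Kronecker modules, in the spirit of \cite{AK}. In section 5 we pass from complexes to smooth curves by the construction underlying Rao's correspondence (\cite{R}).

Finally, the goal from which \cite{K} starts is a formula for the dimension of a reduced component in terms of the graded Betti numbers of its general member. Kleppe obtains one up to a biliaison invariant. In section 6, which is independent of sections 3--5, we show that such a correction is unavoidable. Indeed $\HH(d,g)$ may have arbitrarily many generically smooth components, all of different dimensions, whose general curves have the same Betti numbers and the same cohomology (Theorem~\ref{betti}).

\section{Notations and terminology.}

The field $k$ is algebraically closed, $R=k[X_0,\dots,X_3]$ and $\pp^3=\operatorname{Proj}R$. In sections 3--5 we suppose that $k=\overline{\mathbb Q}$ or that $k$ has characteristic $p>2$. Thus $2$ is invertible and $\Omega_{k/\mathbb Z}=0$. For a curve $C$ we write $\sI_C$, $I_C$ and $\sN_C$ for its ideal sheaf, homogeneous ideal and normal sheaf.

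We fix a ring
\begin{equation}\label{A}
A=P/\mathfrak i,\qquad P=k[x_1,\dots,x_s]_{(x)},
\end{equation}
where $\mathfrak i\subseteq(x)^2$ is minimally generated by $f_1,\dots,f_r$ and $r\ge1$. An \emph{extension} of $A$ is a surjection $A'\to A$ of noetherian local $k$-algebras whose kernel has square zero. It is \emph{split} if it has a $k$-algebra section. For an $A$-module $N$, the trivial extension is denoted by $A\ltimes N$. If $L_{A/k}$ is the cotangent complex, we put
$$H_1(A,N)=H_1(L_{A/k}\otimes^L_AN)=\ker(\mathfrak i/\mathfrak i^2\otimes N\to\Omega_{P/k}\otimes N).$$

For any noetherian local $k$-algebra $A$ and finite $A$-module $N$, we let $W(A,N)$ be the scheme with the same underlying space as $\pp^3_A$ and with structure sheaf
$$\sO_{\pp^3_A}\ltimes\big(N\otimes_A\sO_{\pp^3_A}(-4)\big).$$
It contains $\pp^3_A$ and projects onto it. The \emph{closed fibre} of a perfect complex on $W(A,N)$ or on $\pp^3_A$ is its derived restriction to $\pp^3$.

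If $F$ and $G$ are perfect complexes on $\pp^3_A$, then $\RHom(F,G)$ is represented by a minimal complex of finite free $A$-modules, compatibly with base change. In particular, if $\Ext^i$ vanishes for the closed fibres, then $\Ext^i(F,G\otimes^L_AJ)=0$ for every $A$-module $J$. We use this without further mention.

The deformation functor of a perfect complex $F$ on $\pp^3$ has a hull, with tangent space $\Ext^1(F,F)$ and obstructions in $\Ext^2(F,F)$ (cf.\ \cite{Li}). We let $\nu(F)$ be the number of equations in a minimal presentation of the hull. Then
\begin{equation}\label{nu}
\nu(F)\le\dim\Ext^2(F,F)=\dim\Ext^1(F,F(-4)).
\end{equation}

\section{An invariant of perfect complexes on $W(A,N)$.}

In this section we construct a homomorphism $K_0(W(A,N))\to H_1(A,N)$ and show that each of its possible values is attained by a finite subscheme. We begin with the value which we need.

\begin{lemma}\label{test}
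Let $N$ be the $A$-module with generators $e_1,\dots,e_r$ and relations $\sum_i(\partial f_i/\partial x_j)e_i=0$ for $1\le j\le s$. Put
$$\Phi=\sum_i f_i\otimes e_i\in H_1(A,N).$$
If $A'\to A$ is an extension and $\Phi$ lies in the image of $H_1(A',N)$, then the extension is split.
\end{lemma}

\begin{proof}
Let $J$ be the kernel of $A'\to A$, and lift $P\to A$ to $\psi:P\to A'$. In the Jacobi--Zariski sequence
$$H_1(A',N)\to H_1(A,N)\to J\otimes_AN$$
the class $\Phi$ maps to $\sum\psi(f_i)\otimes e_i$. This element vanishes by assumption. By the presentation of $N$, there are $u_j\in J$ with $\psi(f_i)=\sum_j(\partial f_i/\partial x_j)u_j$ for all $i$. The homomorphism $P\to A'$ given by $x_j\mapsto\psi(x_j)-u_j$ kills every $f_i$, and so defines a section.
\end{proof}

For a commutative ring $S$ and an $S$-module $M$, write $K(S\ltimes M)=K(S)\times\widetilde K(S\ltimes M)$ for the splitting of the $K$-theory spectrum. The second factor is the same for connective and non-connective $K$-theory.

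We need the following theorem (\cite{DM}, Thm.\ 4.1, and \cite{LM}, Thm.\ 9.2 and Cor.\ 5.7). The spectrum $\widetilde K(S\ltimes M)$ is naturally the inverse limit of a tower whose first stage is $\THH(S;M)[1]$ and whose $n$-th layer is
\begin{equation}\label{layer}
\THH\big(S;(M[1])^{\otimes n}\big)_{hC_n}.
\end{equation}
Here $\THH$ is topological Hochschild homology, the tensor power is derived over $S$, and $C_n$ is the cyclic group. The layer \eqref{layer} has no homotopy below degree $n$, and its $\pi_n$ is naturally a quotient of $M^{\otimes n}$.

\begin{lemma}\label{K3}
There is a natural map of spectra $\widetilde K(S\ltimes M)\to L_{S/\mathbb Z}\otimes^L_SM[2]$, and it is surjective on $\pi_3$ if $2$ is invertible in $S$.
\end{lemma}

\begin{proof}
Let $D$ be the fibre of $\widetilde K(S\ltimes M)\to\THH(S;M)[1]$. By \eqref{layer}, $\pi_2D$ is a quotient of $M\otimes M$, so the automorphism $-1$ of $M$ acts trivially on it. The same automorphism acts by $-1$ on $\THH_2(S;M)$. Hence the boundary map $\THH_2(S;M)\to\pi_2D$ is killed by $2$. Its source is $2$-divisible, so it is zero, and $\pi_3\widetilde K(S\ltimes M)\to\THH_2(S;M)$ is surjective.

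We have $\THH(S;M)=\THH(S)\otimes^L_SM$. The map from $\THH(S)$ to derived Hochschild homology $\mathrm{HH}(S/\mathbb Z)$ has a fibre with no homotopy below degree $3$. Moreover $\mathrm{HH}(S/\mathbb Z)$ has a natural complete descending filtration with graded pieces $\Lambda^iL_{S/\mathbb Z}[i]$ (for both facts see \cite{NS}, sect.\ IV.4). The piece for $i=0$ splits off. This gives a map $\THH(S;M)\to L_{S/\mathbb Z}\otimes^L_SM[1]$. It is surjective on $\pi_2$, because the pieces with $i\ge2$ have no homotopy below degree $2$. We take the composition of the two maps.
\end{proof}

Put $W=W(A,N)$ and $\omega=\sO_{\pp^3}(-4)$. Over an affine open set $U\subseteq\pp^3$ we have $W|_U=\Spec(S\ltimes M)$ with $S=A\otimes_k\sO(U)$ and $M=N\otimes_k\omega(U)$. Composing the map of Lemma~\ref{K3} with $L_{S/\mathbb Z}\to L_{S/k}\to L_{S/\sO(U)}$, we get a map
\begin{equation}\label{local}
K(W|_U)\longrightarrow(L_{A/k}\otimes^L_AN)\otimes_k\omega(U)[2],
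\end{equation}
natural in $U$ and in the pair $(A,N)$. It is still surjective on $\pi_3$, since $\Omega_{k/\mathbb Z}=0$ and since $L_{S/k}\to L_{S/\sO(U)}$ has a section.

We use non-connective $K$-theory, which satisfies Zariski descent and localization (\cite{TT}, Thms.\ 7.4 and 8.1). Hence \eqref{local} induces maps on sections over any open set, and on sections with supports. Since $R\Gamma(\pp^3,\omega)=k[-3]$, taking $\pi_0$ of global sections gives a homomorphism
$$c:K_0(W(A,N))\longrightarrow H_1(A,N),$$
natural in $(A,N)$. By naturality with respect to $0\to N$, it vanishes on complexes pulled back from $\pp^3_A$.

Let $B=A\ltimes N$. We identify the part of $W$ where $X_0\ne0$ with $\Spec B[y_1,y_2,y_3]$, and we let $o\in\pp^3$ be the origin. By a \emph{triple} we mean a finite free $B$-module with three commuting nilpotent endomorphisms. Its Koszul resolution shows that a triple is a perfect complex on $W$, supported over $o$.

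\begin{proposition}\label{points}
For every $\Phi\in H_1(A,N)$ there is a closed subscheme $\sZ\subseteq W$ such that $\sO_\sZ$ is a triple and $c(\sO_\sZ)=\Phi$.
\end{proposition}

\begin{proof}
Let $K^o$ be the $K$-theory of perfect complexes on $W$ supported over $o$. It is the total fibre of the cube obtained from $K(B[y])$ by inverting subsets of $\{y_1,y_2,y_3\}$. If $U$ is the torus $y_1y_2y_3\ne0$, the boundary map of the cube and \eqref{local} give a commutative diagram
$$\begin{array}{ccc}
K_3(W|_U)&\longrightarrow&H_1(A,N)\otimes\omega(U)\\
\downarrow&&\downarrow\\
K_0^o&\longrightarrow&H_1(A,N)\otimes H^3_o(\omega).
\end{array}$$
The upper map and the right-hand map are surjective, and so is $H^3_o(\omega)\to H^3(\omega)$. Hence $c$ maps $K_0^o$ onto $H_1(A,N)$.

We claim that triples generate $K^o_0$. Let $\sF$ be a perfect complex over $B[y]$, supported on $y=0$. It is a bounded complex of flat $B$-modules with finitely generated cohomology, so it is perfect over $B$, say of Tor-amplitude $[a,b]$. Put $B_l=B[y]/(y_1^l,y_2^l,y_3^l)$. Since $\varinjlim\RHom(B_l,\sF)=\sF$, there is a map $B_l^{m}[-b]\to\sF$ which is surjective on $H^b$. If $a<b$, its cone has Tor-amplitude $[a,b-1]$ over $B$. If $a=b$, then $\sF$ is a shift of a triple. The claim follows by induction.

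The automorphism $-1$ of $N$ carries triples to triples and changes the sign of $c$. Taking direct sums, we therefore find a single triple $\sE$ with $c(\sE)=\Phi$.

Suppose that $\sE$ is killed by $\mathfrak a=(y_1^l,y_2^l,y_3^l)$ and has $m$ generators. The module $\mathfrak a^m/\mathfrak a^{m+1}$ is free over $B_l$ of rank at least $m$, so there is a surjection $\mathfrak a^m\to\sE$. Let $\sZ$ be defined by its kernel. Then
$$0\to\sE\to\sO_\sZ\to B[y]/\mathfrak a^m\to0$$
is exact. The last term is a triple pulled back from $\pp^3_A$, and we are done.
\end{proof}

\section{Cutting down the obstruction space.}

The closed fibre of $\sZ$ may have a very large obstruction space. In this section we replace its ideal sheaf by a complex with the same invariant $c$ and at most $r$ obstructions.

A \emph{Kronecker module} $K$ consists of finite dimensional vector spaces $K_0,K_1$ and a map $R_1\otimes K_0\to K_1$. Its slope is $\mu(K)=\dim K_0/\dim K_1\in[0,\infty]$. It is \emph{stable} if all non-zero proper submodules have smaller slope. For a coherent sheaf $G$ on $\pp^3$ we let $K^n(G)$ be the Kronecker module formed by $H^0(G(n))$ and $H^0(G(n+1))$.

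We use the following special case of \cite{F}, Thm.\ 3.6. Let $a,b$ be positive integers, let $l$ be sufficiently divisible, and consider the map
\begin{equation}\label{fei}
K_0^{lb}\longrightarrow K_1^{la}
\end{equation}
given by a general $la\times lb$ matrix of linear forms. It is injective if every non-zero submodule of $K$ has slope at most $a/b$. It is surjective if every non-zero quotient of $K$ has slope at least $a/b$.

\begin{lemma}\label{stable}
Let $\sI$ be the ideal sheaf of a finite subscheme of $\pp^3$ of length $\ell\ge1$. For $n\gg0$, the module $K^n(\sI)$ is stable, and its slope increases strictly with $n$.
\end{lemma}

\begin{proof}
Put $I_n=H^0(\sI(n))$. For a subspace $U\subseteq R_n$ let
$$\delta(U)=(n+1)\dim R_1U-(n+4)\dim U .$$
Then $\delta(R_n)=0$. For $n\gg0$ we have $R_1I_n=I_{n+1}$ and $\delta(I_n)=3\ell$. Since
$$\frac{\dim R_1U}{\dim U}=\frac{n+4}{n+1}+\frac{\delta(U)}{(n+1)\dim U},$$
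the statement on slopes follows, and for stability it suffices to prove $\delta(U)>3\ell$ whenever $0\ne U\subsetneq I_n$.

Let $u>\ell$ be the codimension of $U$ in $R_n$. If $u\le n$, Macaulay's theorem shows that $R_1U$ has codimension at most $u$, so $\delta(U)\ge3u$.

Suppose $u>n$, and let $\Lambda$ be the set of the first $\dim U$ monomials of degree $n$ in lexicographic order. By Macaulay's theorem $\delta(U)\ge\delta(\Lambda)$. Count the pairs $(w,i)$, where $w$ is a monomial in $R_1\Lambda$, with weight $\deg_{X_i}w$. The total weight is $(n+1)\dim R_1\Lambda$, and the pairs with $w/X_i\in\Lambda$ have weight $(n+4)|\Lambda|$. Hence
\begin{equation}\label{count}
\delta(\Lambda)=\sum_{w\in R_1\Lambda}\ \sum_{i:\ w/X_i\notin\Lambda}\deg_{X_i}w .
\end{equation}
Let $e$ be the least exponent of $X_0$ in $\Lambda$, attained at $v$. If $e>3\ell$, the single pair $(vX_3,0)$ suffices.

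If $e\le3\ell$, consider for each $0\le j\le n-e-1$ the monomials $X_0^iX_2^jX_3^{n-i-j}$ with $0\le i\le e+1$. The one with $i=e+1$ belongs to $\Lambda$. The one with $i=0$ does not, because $u>n$. Thus each $j$ gives a monomial $v\in\Lambda$, divisible by $X_0$, with $vX_3/X_0\notin\Lambda$. By \eqref{count} we get $\delta(\Lambda)\ge n-e$, which exceeds $3\ell$ for $n>6\ell$.
\end{proof}

\begin{lemma}\label{probe}
Let $\sI$ be as in Lemma~\ref{stable}, and put $\Xi=\Ext^1(\sI,\sI(-4))$. There is a complex
$$S=\big[\sO(-n-1)^{a}\to\sO(-n)^{b}\big],$$
in degrees $-1$ and $0$, with the following properties, where $T=\Ext^1(S,\sI(-4))$.

{\rm (i)} $\Ext^i(S,\sI)=0$ for $i\ne0$, and $\Ext^i(S,\sI(-4))=0$ for $i\ne1$.

{\rm (ii)} $\Ext^1(S,S(-4))=0$.

{\rm (iii)} $\dim T\ge\dim\Xi$, and composition induces a surjection $\Hom(S,\sI)\to\Hom_k(\Xi,T)$.
\end{lemma}

\begin{proof}
Consider the universal extension
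\begin{equation}\label{univ}
0\to\sI(-4)\otimes\Xi^\vee\to E\to\sI\to0 .
\end{equation}
Take $n\gg0$, and put $K=K^n(\sI)$ and $K'=K^{n-4}(\sI)$. Then $K^n(E)$ is an extension of $K$ by $K'\otimes\Xi^\vee$. By Lemma~\ref{stable}, $K$ and $K'$ are stable and $\mu(K')<\mu(K)$. Hence every non-zero quotient of $K^n(E)$ has slope at least $\mu(K')$.

We claim that the inequality is strict. Otherwise $K^n(E)$ has a stable quotient $Q$ of slope $\mu(K')$. Since $\Hom(K,Q)=0$, the map $K'\otimes\Xi^\vee\to Q$ is non-zero. So $Q\cong K'$, and this map is given by some $0\ne\xi\in\Xi$. The module $\bigoplus_{v\ge n}H^0(E(v))$ has a linear presentation, so $K^n(E)\to K'$ comes from a map of sheaves $E\to\sI(-4)$. This map splits the push-out of \eqref{univ} along $\xi$. That push-out has class $\xi$, a contradiction.

There are only finitely many slopes of quotients, so we can choose $a/b$ strictly between $\mu(K')$ and all of them. Replace $(a,b)$ by a sufficiently divisible multiple, and let $S$ be general. For each sheaf $G$ in \eqref{univ}, $\RHom(S,G)$ is the complex
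$$H^0(G(n))^b\to H^0(G(n+1))^a$$
in degrees $0$ and $1$. By \eqref{fei} we get $\Hom(S,\sI(-4))=0$ and $\Ext^1(S,E)=0$. The long exact sequence of \eqref{univ} now gives (i) and the surjectivity in (iii). Moreover $\dim T=a\dim K'_1-b\dim K'_0$ is positive, and is as large as we wish for a large multiple.

Finally $S^\vee\otimes S(-4)$ consists of sums of $\sO(-5)$, $\sO(-4)$ and $\sO(-3)$, in degrees $-1$, $0$ and $1$. Its hypercohomology vanishes in degrees less than $2$, which proves (ii).
\end{proof}

\begin{proposition}\label{complex}
Let $N$ and $\Phi$ be as in Lemma~\ref{test}. There is a perfect complex $\sF$ on $W(A,N)$ with $c(\sF)=-\Phi$ whose closed fibre $F$ satisfies $\nu(F)\le r$.
\end{proposition}

\begin{proof}
Take $\sZ$ from Proposition~\ref{points}. Let $\sI_W$ be its ideal sheaf, and let $\sI_A$ and $\sI$ be the restrictions of $\sI_W$ to $\pp^3_A$ and $\pp^3$. Then $c(\sI_W)=-\Phi$. Since $\sO_\sZ$ is free over $B$, there is an exact sequence of $\sO_{\pp^3_A}$-modules
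\begin{equation}\label{xi}
0\to\sI_A(-4)\otimes_AN\to\sI_W\to\sI_A\to0 .
\end{equation}
Pushing it out along $\varphi\in\Hom_A(N,k)$, we get a class $\xi_\varphi\in\Xi=\Ext^1(\sI,\sI(-4))$.

The linear map $\varphi\mapsto\xi_\varphi$ is injective. Indeed, if $\xi_\varphi=0$, then the sheaf induced by $\sI_W$ on $W(A,k)$ is the pull-back of $\sI_A$. By the naturality of $c$, the element $\sum\varphi(e_i)f_i$ then vanishes in $H_1(A,k)=\mathfrak i/(x)\mathfrak i$, so $\varphi=0$. Let $\Xi_N\subseteq\Xi$ be the image of this map. It has dimension $r$.

Take $S$ and $T$ from Lemma~\ref{probe}. By (iii) there is a map $u:S\to\sI$ such that
\begin{equation}\label{kernel}
\ker(\Xi\to T,\ \xi\mapsto\xi\circ u)=\Xi_N .
\end{equation}
We show that $u$ lifts to $\sI_W$. By (i), the $A$-modules $\Hom(S,\sI_A)$ and $T_A=\Ext^1(S,\sI_A(-4))$ are free and commute with base change. So \eqref{xi} gives an exact sequence
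$$\Hom(S,\sI_W)\to\Hom(S,\sI_A)\xrightarrow{\ \partial\ }T_A\otimes_AN .$$
The map $\partial\otimes k$ is $\Hom(S,\sI)\to\Hom_k(\Xi_N,T)$, which is surjective by (iii). Hence $\partial$ is surjective by Nakayama's lemma, and therefore $\ker\partial$ maps onto $\ker(\partial\otimes k)$. The latter contains $u$, so $u$ lifts.

Pull $S$ back to $W$, and let $\sF$ be the cone of the lifted map. Then $c(\sF)=c(\sI_W)=-\Phi$, and $F$ is the cone of $u$. The complex $\RHom(F,F(-4))$ has a filtration with successive pieces
$$\RHom(S[1],\sI(-4)),\quad\RHom(\sI,\sI(-4))\oplus\RHom(S,S(-4)),\quad\RHom(\sI,S(-4)[1]).$$
By (i) and (ii), their first cohomology groups are
$$\Hom(S,\sI(-4))=0,\qquad\Xi,\qquad\Ext^2(\sI,S(-4))\cong\Ext^1(S,\sI)^\vee=0 .$$
The connecting map from $\Xi$ to the second cohomology $T$ of the first piece is composition with $u$, up to sign. By \eqref{kernel}, $\dim\Ext^1(F,F(-4))\le r$, and we conclude by \eqref{nu}.
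\end{proof}

\section{The equations of $\HH(d,g)$ at a smooth curve.}

In this section we pass from the complex of Proposition~\ref{complex} to a vector bundle and then to a smooth curve. Both steps rest on the following observation.

\begin{lemma}\label{cone}
Let $F$ be a perfect complex on $\pp^3$ with $H^1(F(n))=H^1(F(n-4))=0$, and let $F'$ be the cone of a map $u:\sO(-n)^m\to F$. Then $\Ext^2(F',\sO(-n))=0$, and the deformation functor of the pair $(F,u)$ is smooth over those of $F$ and of $F'$. In particular $\nu(F)=\nu(F')$.
\end{lemma}

\begin{proof}
The obstruction to lifting $u$ along a lifting of $F$ lies in $H^1(F(n))^m=0$. To give the pair is the same as to give $F'$ together with its map to $\sO(-n)^m[1]$. The obstruction to lifting this map along a lifting of $F'$ lies in $\Ext^2(F',\sO(-n))^m$. By duality
$$\Ext^2(F',\sO(-n))^\vee\cong H^1(F'(n-4))\cong H^1(F(n-4))=0 .$$
Thus both morphisms are smooth. It follows that the hulls for $F$ and $F'$ become isomorphic after adjoining variables.
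\end{proof}

\begin{proposition}\label{bundle}
There is a vector bundle $V$ of rank at least $2$ on $\pp^3_A$, with closed fibre $V_0$, such that $\nu(V_0)\le r$ and such that every extension of $A$ over which $V$ lifts is split.
\end{proposition}

\begin{proof}
Start with $\sF$ from Proposition~\ref{complex}, shifted so that the highest cohomology sheaf of its closed fibre $F$ is in degree $0$. For $n\gg0$, the complexes $F(n)$ and $F(n-4)$ have no hypercohomology in positive degrees, and there is a map $u:\sO(-n)^m\to F$ which is surjective on that cohomology sheaf. The first vanishing allows us to lift $u$ to $\pp^3_A$, and the second to lift it further to $W$.

Replace $\sF$ by the cone of the lifted map. This does not change $c(\sF)$, and by Lemma~\ref{cone} it does not change $\nu(F)$. After finitely many such steps $F$ is a shifted sheaf, and after three more it is a shifted vector bundle, of rank at least $2$ if $m$ is large. We get a vector bundle $\sV$ on $W$ with $c(\sV)=\pm\Phi$. Let $V$ be its restriction to $\pp^3_A$. Then $\nu(V_0)\le r$.

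Suppose that $V$ lifts to a bundle $V'$ over an extension $A'$. The structure sheaf of $W(A',N)$ is the fibre product of $\sO_{\pp^3_{A'}}$ and $\sO_W$ over $\sO_{\pp^3_A}$. Hence $V'\times_V\sV$ is a vector bundle on $W(A',N)$ which restricts to $\sV$. By the naturality of $c$, the class $\Phi$ comes from $H_1(A',N)$. The extension is split by Lemma~\ref{test}.
\end{proof}

We now come to the main result.

\begin{theorem}\label{main}
Let $k$ be $\overline{\mathbb Q}$ or an algebraically closed field of odd characteristic. Let $A=k[x]_{(x)}/(f_1,\dots,f_r)$ be minimally presented, as in \eqref{A}. Then there is a flat family $C_A\subseteq\pp^3_A$, whose closed fibre $C$ is a smooth connected curve of some degree $d$ and genus $g$, with the following properties.

{\rm (i)} The family $C_A$ lifts to a flat family in $\pp^3_{A'}$, for an extension $A'\to A$, if and only if the extension is split.

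{\rm (ii)} There are finite sets of variables $t$ and $z$, and power series $q_i\in(z)^2$, such that
$$\widehat{\sO}_{\HH(d,g),(C)}[[t]]\ \cong\ k[[x,z]]/(f_1+q_1,\dots,f_r+q_r).$$
\end{theorem}

\begin{proof}
Take $V$ from Proposition~\ref{bundle}, of rank $\rho$, and let $n\gg0$. By Kleiman's Bertini theorem (\cite{Kl}), a general map $u:\sO(-n)^{\rho-1}\to V_0$ degenerates along a smooth curve $C$, and its maximal minors give an exact sequence
\begin{equation}\label{rao}
0\to\sO(-n)^{\rho-1}\to V_0\to\sI_C(h)\to0,\qquad h=c_1(V_0)+(\rho-1)n .
\end{equation}
The curve is non-empty, since $\sO(h)$ is not a summand of $V_0$ for large $h$. It is connected, since $H^1(V_0(-h))=0$ implies $H^1(\sI_C)=0$.

For any lifting of $(V_0,u)$ to a local base, the minors give a complex of vector bundles which lifts the resolution of $\sO_C(h)$ in \eqref{rao}. This complex therefore resolves a flat family of curves. Since $H^1(V_0(n))=0$, the map $u$ lifts to $V$, and we obtain $C_A$.

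(i) A section of $A'\to A$ gives a lifting by base change. Conversely, suppose that $C_A$ lifts to $A'$. We have $\Ext^2(\sI_C(h),\sO(-n))=0$ by Lemma~\ref{cone}. Hence the class of the extension
$$0\to\sO(-n)^{\rho-1}\to V\to\sI_{C_A}(h)\to0$$
lifts to $A'$, and so does $V$. By Proposition~\ref{bundle}, $A'\to A$ is split.

(ii) The same lifting argument, over artinian rings, shows that the deformation functor of $(V_0,u)$ is smooth over the local Hilbert functor of $C$. It is also smooth over the deformation functor of $V_0$. Hence a minimal presentation of $\widehat{\sO}_{\HH(d,g),(C)}$ has $\nu(V_0)\le r$ equations.

The family $C_A$ defines a map $\sO_{\HH(d,g),(C)}\to A$. By adjoining variables $t$ and localizing, we make it a surjection $O\to A$ of local rings, with kernel $\mathfrak j$. The universal family lifts $C_A$ to $O/\mathfrak j^2$. By (i) there is a section $A\to O/\mathfrak j^2$.

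Lift the images of the $x_j$ under this section to $O$, and complete them by elements $z$ of $\mathfrak j$ to a minimal set of generators of the maximal ideal. This gives a minimal presentation $\widehat O=k[[x,z]]/\mathfrak b$, in which $\mathfrak j\widehat O=(f_1,\dots,f_r,z)$. Because the section is a ring homomorphism, $f_i(x)\in\mathfrak j^2$. By Nakayama's lemma $\mathfrak j\widehat O=(z)$, so there are $q_i\in(z)^2$ with $f_i+q_i\in\mathfrak b$.

Setting $z=0$ maps $\mathfrak b$ into $\mathfrak i\,k[[x]]$ and sends these $r$ elements to its minimal generators. Hence they are linearly independent in $\mathfrak b/(x,z)\mathfrak b$. Since $\mathfrak b$ needs at most $r$ generators, they generate it.
\end{proof}

\begin{remark}
The proof works for every $n\gg0$ and every general $u$ in \eqref{rao}. The curves so obtained are of unbounded degree, and they all belong to the biliaison class which corresponds to $V_0$ (\cite{R}).
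\end{remark}

\begin{example}\label{cross}
Let $k=\overline{\mathbb Q}$ and $f_\lambda=x_1x_2(x_1-x_2)(x_1-\lambda x_2)$ with $\lambda\ne0,1$. Theorem~\ref{main} gives a smooth space curve at which $\HH(d,g)$ is, up to a smooth factor, a hypersurface $f_\lambda+q=0$ with $q\in(z)^2$. The extension defined by $f_{\lambda+\epsilon}$, where $\epsilon^2=0$, is not split. So the family over the four lines $f_\lambda=0$ cannot follow even a first order change of their cross ratio.
\end{example}

\begin{remark}
By base change, Theorem~\ref{main}~{\rm(ii)} holds over $\mathbb C$ whenever the $f_i$ have algebraic coefficients. Part {\rm(i)} fails over $\mathbb C$ for transcendental $\lambda$ in Example~\ref{cross}. Indeed $\HH(d,g)$ is defined over $\mathbb Q$, so a derivation of $\mathbb C$ sending $\lambda$ to $1$ transports any family over $f_\lambda=0$ to one over $f_{\lambda+\epsilon}=0$.
\end{remark}

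\section{The dimension of reduced components and Betti numbers.}

In this section $k$ may have any characteristic. For the general curve $C$ of a generically smooth component $V$ of $\HH(d,g)$, Kleppe proves
$$\dim V=1+\delta^2_C(-4)-{\rm sumext}(C),$$
where $\delta_C^2(-4)$ is determined by the graded Betti numbers and the cohomology of $C$, and ${\rm sumext}(C)$ is a biliaison invariant (\cite{K}, sections 3 and 9). We show that the last term is not determined by these numbers.

The idea is that line bundles on curves of different genera may have linear resolutions of the same shape. For twisted and plane cubics this is familiar from \cite{FT}.

\begin{theorem}\label{betti}
For every $e\ge4$ there are integers $d,g$ and generically smooth components $V_0,\dots,V_{e-3}$ of $\HH(d,g)$ such that
$$\dim V_j=\dim V_0+j .$$
Their general curves are smooth and connected, have the same graded Betti numbers, and have the same numbers $h^i(\sI_C(v))$ for all $i$ and $v$.
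\end{theorem}

\begin{proof}
Fix $0\le j\le e-3$. Let $\Gamma\subseteq\pp^3$ be a smooth connected non-special curve of degree $e$ and genus $j$, and let $L$ be a line bundle on $\Gamma$ with $H^0(L(-1))=H^1(L(-1))=0$. The module $D=\bigoplus_vH^0(L(v))$ is Cohen--Macaulay and has a linear resolution
\begin{equation}\label{ulrich}
0\to R(-2)^e\xrightarrow{\ \alpha\ }R(-1)^{2e}\xrightarrow{\ \beta\ }R^e\to D\to0 .
\end{equation}
Let $\Sigma$ be the scheme of all pairs of matrices of this shape with $\beta\alpha=0$. The pairs $(\Gamma,L)$ depend on $4e+j$ parameters, and the choice of bases on $6e^2-1$ more. On the other hand, since $D$ has depth $2$,
$$\dim\Ext^1_R(D,D)_0\le\dim\Ext^1(L,L)\le h^1(\sO_\Gamma)+h^0(\sN_\Gamma)=j+4e .$$
Hence $\Sigma$ is smooth at $(\alpha,\beta)$, of dimension $6e^2+4e-1+j$.

The cokernel of the transpose of $\alpha$ has dimensions $e,2e,3e,4e$ in degrees $-2,-1,0,1$. Extend $\alpha$ by a general second component to
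$$\alpha':R(-2)^e\to R(-1)^{2e}\oplus R(1)^{4e}.$$
Then the cokernel $M'$ of the transpose of $\alpha'$ has dimensions $e,2e,3e$ in degrees $-2,-1,0$ and vanishes in all other degrees. So the sheaf $G=\coker\alpha'$ is a vector bundle of rank $5e$. Extended by zero, $\beta$ induces a map $G\to\sO^e$ with cokernel $L$. Choose $m\ge5$, the same for all $j$, so that the sections of $G^\vee(m)$ generate first order jets. Let $\gamma:G\to\sO(m)^{4e+1}$ be general.

We claim that $(\beta,\gamma)$ degenerates along a smooth curve $C$. At a point outside $\Gamma$, the degeneracy locus is that of the $(4e+1)\times4e$ matrix $\gamma|_{\ker\beta}$, whose first order jet is arbitrary. The jets for which the locus contains the point and is not a smooth curve there have codimension at least $4$.

At a point of $\Gamma$, the map $\beta$ is locally the sum of an identity matrix and a row $(v_1,v_2,0,\dots,0)$, where $v_1,v_2$ are equations of $\Gamma$. After removing the identity block we are left with this row and a square matrix $\gamma'$ with arbitrary jet. The point lies on $C$ if and only if $\det\gamma'$ vanishes there. For a general such jet, $C$ is defined by $\det\gamma'$ and a combination of $v_1,v_2$, and these have independent differentials. So the bad jets have codimension at least $2>\dim\Gamma$, and the claim follows.

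Since $H^1(G(v))=0$ for all $v$, the maximal minors of $(\beta,\gamma)$ give a minimal resolution
\begin{equation}\label{res}
0\to R(-2)^e\to R(-1)^{2e}\oplus R(1)^{4e}\to R^e\oplus R(m)^{4e+1}\to I_C(h)\to0,
\end{equation}
where $h=m(4e+1)-4e$. By duality $H^1(\sI_C(h+v))\cong(M'_{-v-4})^\vee$. Thus the Betti numbers and the cohomology of $C$ do not depend on $j$, and $C$ is connected.

The Rao module $M$ of $C$ lives in degrees $h-4$, $h-3$ and $h-2$, while $I_C$ is generated in degrees $h-m$ and $h$. Hence $\Hom_R(I_C,M)_0=0$, and therefore (\cite{K}, sect.\ 2)
\begin{equation}\label{tangent}
H^0(\sN_C)\cong\Ext^1_R(I_C,I_C)_0 .
\end{equation}

Let $\Sigma'$ be the scheme of all complexes with the same three free modules as \eqref{res}. There are no non-zero maps $R(1)\to R$ of degree $0$, so its equations are $\beta\alpha=0$ and $\gamma\alpha'=0$. The latter are linear in $\gamma$, and they are independent because $M'_m=0$. So $\Sigma'\to\Sigma$ is smooth at our point, of relative dimension independent of $j$.

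Near this point the minors define a morphism $\Sigma'\to\HH(d,g)$. By \eqref{tangent}, its tangent map is the surjection from $1$-cocycles to $H^1$ in the complex $\Hom^\bullet$ of degree $0$ endomorphisms of the resolution \eqref{res}. As $\Sigma'$ is smooth, $\HH(d,g)$ is smooth at $(C)$ and the morphism is smooth. In particular the general curve of the component $V_j$ through $(C)$ has the same Betti numbers and cohomology as $C$.

Finally, $\Hom^\bullet$ has $H^0=k$ and no cohomology in negative degrees. So the space of $1$-coboundaries has dimension
$$\dim\Hom^0-\dim\Hom^{-1}+\dim\Hom^{-2}-1,$$
which does not depend on $j$. It follows that $\dim V_j-j$ is independent of $j$.
\end{proof}

\end{document}
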